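# Phase transitions in smooth, uniformly hyperbolic coupled map lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every orientation-preserving $C^2$ expanding circle map and every $d\ge2$, we construct an analytic nearest-neighbour coupling on $\mathbb Z^d$ for which the infinite lattice has several regular SRB measures. The coupling can be arbitrarily $C^1$-small, so every finite periodic lattice remains expanding and conjugate to the uncoupled one. Coexistence persists under $C^2$-small perturbations of the coupling. The construction also works for lattices of cat maps. For expanding maps of large degree, we obtain an analytic example in dimension one.

## 1. The problem and the results

### Previous work

Bunimovich and Sinai [BS] related a $d$-dimensional lattice of expanding maps to a $(d+1)$-dimensional spin system. This raised the question of whether the infinite lattice can have several SRB measures while each finite lattice has only one.

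For weak coupling there is no transition [BS, PS, BK1, KL]. Bricmont and Kupiainen proved this for smooth expanding circle maps with smooth couplings. About that setting they wrote: "The investigation of a possible 'low temperature' phase is an open problem" [BK2, §1].

The strongest results on coexistence that I know are the following.

- Gielis and MacKay [GM] built discontinuous piecewise affine lattices that reproduce probabilistic cellular automata with several phases.
- Bardet and Keller [BaK] proved a transition on $\mathbb Z^2$ with a linear coupling on an interval. Their specially designed local map has very many branches. It can be made an analytic circle map, but the coupling is then discontinuous on the circle.
- De Maere [dM] proved a transition on $\mathbb Z$, with a discontinuous coupling and a non-mixing local map.
- Transitions are known for all-to-all coupling [BKZ, BL], and through the appearance of stable solutions, which destroys expansion [BC].

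To my knowledge, no transition was known for a smooth lattice with local coupling that stays uniformly expanding or Anosov. We give such transitions.

### Setting

We consider two kinds of local map $f:Y\to Y$.

- **(C)** $Y=\mathbb T=\mathbb R/\mathbb Z$, and $f$ is $C^2$ with $f'\ge\lambda>1$. After a rotation, $f(0)=0$. Put $\xi=1$.
- **(A)** $Y=\mathbb T^2$, and $f\in SL(2,\mathbb Z)$ has an eigenvalue $\lambda>1$ with unit eigenvector $\xi$.

Define $p:\mathbb R\to Y$ by $p(u)=u\xi$. Let $\tilde f$ be the diffeomorphism of $\mathbb R$ fixing $0$ with $p\tilde f=fp$. Tildes will always denote such lifts through $p$. Single-site maps act on configurations coordinatewise.

A *coupling* is a function $h:Y^{\mathcal N}\to\mathbb R$, with $\mathcal N\subset\mathbb Z^d$ finite. It defines maps of $Y^{\mathbb Z^d}$ by
$$\Phi_h(x)_i=x_i+h\big((x_{i+j})_{j\in\mathcal N}\big)\,\xi,\qquad T_h=\Phi_h\circ f .$$
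We put $\|h\|_{C^1}=\sup|h|+\sum_j\sup\|D_jh\|$.

A probability measure $\mu$ on $Y^{\mathbb Z^d}$ is *$a$-regular* if
$$\mu(A+p(z))\le e^{a\|z\|_1}\mu(A)$$
for all Borel sets $A$ and all finitely supported $z\in\mathbb R^{\mathbb Z^d}$. A **phase** is a $T_h$-invariant probability measure that is $a$-regular for some $a$.

In case (C), $a$-regularity means that every finite marginal has a density whose logarithm is $a$-Lipschitz for the $\ell^1$ metric. Phases are therefore regular SRB measures in the sense of [BK1, Definitions 1 and 2]. In case (A), it is the corresponding condition along unstable leaves. Some uniformity is needed, because absolute continuity of the marginals alone allows spurious non-uniqueness [JJ].

### Results

**Theorem 1.** Let $f$ be as in (C) or (A). Let $d\ge2$ and $q\ge2$, let $\mathcal N\supset\{0,e_1,e_2\}$ be finite, and let $\eta>0$ be sufficiently small. There is a trigonometric polynomial $h(x_0,x_{e_1},x_{e_2})$ with $\|h\|_{C^1}<\eta$ such that the following hold.

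1. For $0\le\varepsilon\le1$, the map $T_{\varepsilon h}$ on any finite periodic lattice is expanding in case (C) and Anosov in case (A), uniformly in $\varepsilon$ and in the volume. It is conjugate to the uncoupled map and has a unique SRB measure.
2. On $\mathbb Z^d$, the map $T_{\varepsilon h}$ has exactly one phase for $\varepsilon=0$. In case (C), this holds for all small $\varepsilon$.
3. For every $h'$ in a neighbourhood of $h$ in $C^2(Y^{\mathcal N})$, the map $T_{h'}$ has at least $q$ linearly independent translation-invariant phases. This includes $h'=\varepsilon h$ for $\varepsilon$ near $1$.

For example, $f$ may be the doubling map or Arnold's cat map. The theorem also shows that $C^{1+\alpha}$-smallness of the coupling in the uniqueness theorem of [BK1] cannot be weakened to $C^1$-smallness, even for analytic nearest-neighbour couplings.

**Theorem 2.** Let $d=1$. There are an integer $k$ and a real-analytic coupling $h(x_{-1},x_0,x_1)$ such that, for $f(x)=kx$, the maps $T_{\varepsilon h}$ are expanding uniformly in $\varepsilon\in[0,1]$ and in the volume. They have exactly one phase for small $\varepsilon$, and at least two translation-invariant phases for $\varepsilon=1$.

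The couplings are designed for the purpose, and nothing is claimed about diffusive coupling. The coupling in Theorem 2 is not $C^1$-small.

### The idea

We start from the mechanism of Maquera, Pereira and Tanzi [MPT]. If each node of a network sees the others only through averages, its local field can be frozen. The node then follows an expanding *fibre map*, and equilibria solve a self-consistency equation on the graph. They use this on dense graphs to prove uniqueness.

A lattice site has too few neighbours to average over, but it has arbitrarily many digits. Our coupling writes a small bias into the $m$-th digit of a site. About $m$ steps later, that digit has moved to the front, where the bias is read by averaging over $N$ digits. This gives a self-consistent system on a sparse graph, which we arrange to have $q$ stable solutions. Because the writing is done at a tiny scale, the coupling is $C^1$-small.

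The use of Toom's automaton goes back to [GM]. Amplifying a weak bias over a long window is the idea of Bramson and Kalikow [BrK], which Quas [Qu] used for $C^1$ expanding maps. Section 5 uses a map with many branches as a random generator, as in [BaK].

### Quoted results

Besides the classical theory of expanding and Anosov maps (see [Bo]), we use three theorems.

**Weak coupling** ([BK1, Theorem 3], specialised). In case (C), fix a $C^2$ coupling $h$. For small $\varepsilon$ there is a measure $\mu_\varepsilon$ such that $(T_{\varepsilon h}^t)_*\nu\to\mu_\varepsilon$ weakly for every regular $\nu$. In particular, there is at most one phase.

**Toom's stability theorem** ([To]; see [Po, Theorem 4]). Let $R$ be a monotone, translation-invariant, finite-range map on subsets of $\mathbb Z^2$. Suppose that every finite set is sent to $\emptyset$ by some iterate of $R$. Then there is $\varepsilon_0\in(0,1)$ with the following property. If random sets $\Sigma_n$ satisfy $\Sigma_0=\emptyset$ and
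$$\mathbb P\big(i\in\Sigma_n\,\triangle\,R(\Sigma_{n-1})\text{ for all }(i,n)\in A\big)\le\varepsilon_0^{|A|}$$
for every finite $A\subset\mathbb Z^2\times\{1,2,\dots\}$, then $\mathbb P(i\in\Sigma_n)\le1/3$ for all $i,n$.

**Gács's theorem** ([Ga]; used only for Theorem 2). There are a finite alphabet $\mathcal A$, a rule $\mathrm{Tr}:\mathcal A^3\to\mathcal A$, a map $\mathrm{bit}:\mathcal A\to\{0,1\}$, configurations $\omega^0,\omega^1\in\mathcal A^{\mathbb Z}$ and $\varepsilon_1\in(0,1)$ with the following property. Let $\sigma(t)$ be a random sequence of configurations with $\sigma(0)=\omega^c$. Suppose that for all $t$ and all finite $A\subset\mathbb Z$,
$$\mathbb P\big(\sigma_i(t+1)\ne \mathrm{Tr}(\sigma_{i-1}(t),\sigma_i(t),\sigma_{i+1}(t))\ \ \forall i\in A\ \big|\ \sigma(0),\dots,\sigma(t)\big)\le\varepsilon_1^{|A|}.\tag{1}$$
Then $\mathbb P(\mathrm{bit}(\sigma_i(t))=c)\ge2/3$ for all $i,t$.

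## 2. Regular measures and rare events

Define regularity on $\mathbb R^{\mathbb Z^d}$ in the same way, with $p$ replaced by the identity. Again it means that the finite marginals have log-Lipschitz densities.

Projection by $p$ preserves $a$-regularity, and the $a$-regular measures on $Y^{\mathbb Z^d}$ form a convex, weakly compact set. So if all iterates of a measure are $a$-regular, every limit point of their time averages is a phase.

Call a translation-invariant map $U$ of $\mathbb R^{\mathbb Z^d}$ *$(\theta,D)$-admissible* if its component $U_0$ is a $C^2$ function of finitely many coordinates and
$$\inf\partial_0U_0-\sum_{j\ne0}\sup|\partial_jU_0|\ge\theta^{-1},\qquad\sum_{j,k}\sup|\partial_j\partial_kU_0|\le D .$$
Here $\theta>0$ need not be less than $1$.

**Lemma 3.** If $U$ is $(\theta,D)$-admissible and $\mu$ is $a$-regular, then $U_*\mu$ is $(\theta a+\theta^2D)$-regular.

*Proof.* A given finite marginal of $U_*\mu$ is unchanged if we replace $U$ by its periodic version on a large box $\Lambda$, and $\mu$ by its marginal on $\Lambda$. Let $\rho$ be the density of that marginal.

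On $\mathbb R^\Lambda$ we have $\|DU\,z\|_1\ge\theta^{-1}\|z\|_1$. By Hadamard's global inverse theorem, $U$ is a diffeomorphism, and $U^{-1}$ is $\theta$-Lipschitz in $\ell^1$. The entries of $DU^{-1}$ are bounded by $\theta$, so
$$\big|\partial_j\log|\det DU|\big|=|\operatorname{tr}(DU^{-1}\partial_jDU)|\le\theta D .$$
The new log-density is $(\log\rho-\log|\det DU|)\circ U^{-1}$, which is $\theta(a+\theta D)$-Lipschitz. Taking marginals preserves this bound. ∎

The next lemma replaces independence in space and time.

**Lemma 4.** Let $\theta<1$ and $a=1+D/(1-\theta)$. Let $u(0)$ have an $a$-regular law, and let $u(t+1)=U^{(t)}(u(t))$, with every $U^{(t)}$ being $(\theta,D)$-admissible. Then every $u(t)$ has an $a$-regular law.

Suppose also that the $r$-neighbourhood of a Borel set $E\subset\mathbb R$ meets every unit interval in measure at most $\delta\in(0,1)$, and that
$$\theta^n\big(a+r^{-1}\log(1/\delta)\big)\le1 .$$
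Let $A\subset\mathbb Z^d\times\mathbb N$ be a finite set in which distinct times differ by at least $n$. Then
$$\mathbb P\big(u_i(t)\in E\text{ for all }(i,t)\in A\big)\le(2e^a\delta)^{|A|}.$$

*Proof.* The first claim follows from Lemma 3 and $\theta a+D\le a$. More generally, an $a'$-regular law becomes $(\theta^ka'+a-1)$-regular after $k$ steps.

Put $w(u)=\delta^{\min(1,\operatorname{dist}(u,E)/r)}$. Then $w=1$ on $E$, the integral of $w$ over a unit interval is at most $2\delta$, and $\log w$ is $r^{-1}\log(1/\delta)$-Lipschitz.

Let $\mu$ be $a$-regular, with marginal density $\rho$ on a finite set $\Lambda$. On each unit cube, the supremum of $\rho$ is at most $e^{a|\Lambda|}$ times its integral. Summing over cubes gives
$$\int\prod_{i\in\Lambda}w(u_i)\,d\mu\le(2e^a\delta)^{|\Lambda|}.$$
After normalisation, the measure $\prod_{i\in\Lambda}w(u_i)\,d\mu$ is $(a+r^{-1}\log(1/\delta))$-regular. It is therefore $a$-regular again after $n$ or more steps. Applying this at the successive times of $A$ gives
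$$\mathbb E\prod_{(i,t)\in A}w(u_i(t))\le(2e^a\delta)^{|A|}.\qquad∎$$

## 3. The fibre maps

Let $v(y)=\sin2\pi y_1$, where $y_1$ is the first coordinate of $y\in Y$. Let $G_\tau$ be the flow of the vector field $v\xi$. The fibre maps are
$$F_\tau=G_\tau\circ f .$$

We also need the pullback of this flow by $f^m$. Put $v_m=(v\circ f^m)/(f^m)'$ in case (C), and $v_m=\lambda^{-m}v\circ f^m$ in case (A). Then
$$|v_m|\le\lambda^{-m},\qquad\|Dv_m\|\le C_1,$$
with $C_1$ independent of $m$. In case (A) this follows from $\|f^m\|=O(\lambda^m)$. In case (C) it follows from the distortion bound
$$\frac{|(f^m)''|}{((f^m)')^2}\le\sup\frac{|f''|}{(f')^2}\,\sum_{j\ge0}\lambda^{-j}.\tag{2}$$

The flow $g_\tau$ of $v_m\xi$ satisfies $\tilde f^m\tilde g_\tau=\tilde G_\tau\tilde f^m$. Write
$$g_\tau(y)=y+\kappa_m(\tau,y)\xi,\qquad\kappa_m(\tau,y)=\int_0^\tau v_m(g_sy)\,ds .$$
The function $\kappa_m$ is $C^2$; in case (C) this follows from $\tilde g_\tau=\tilde f^{-m}\tilde G_\tau\tilde f^m$. For $0\le\tau\le1$, the bounds on $v_m$ and Gronwall's inequality give
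$$|\kappa_m|,\ |\partial_\tau\kappa_m|\le\lambda^{-m},\qquad\|D_y\kappa_m\|\le e^{C_1\tau}-1.\tag{3}$$

Fix $\tau_*\in(0,\frac12]$ so small that
$$e^{C_1\tau_*}-1<\eta/2,\qquad\lambda e^{-2\pi\tau_*}>\lambda^{1/2},$$
and that structural stability applies to $F_\tau$ for $0\le\tau\le\tau_*$. These maps are expanding in case (C), and transitive Anosov with unstable direction $\xi$ in case (A).

Let $H_\tau$ be the bi-Hölder conjugacy close to the identity with $H_\tau F_\tau=fH_\tau$. It fixes $0$ and has the lift
$$\tilde H_\tau=\lim_{n\to\infty}\tilde f^{-n}\tilde F_\tau^n,\qquad|\tilde H_\tau-\mathrm{id}|\le C_0:=\frac1{\lambda-1}.\tag{4}$$
The convergence and the bound follow from $|\tilde F_\tau-\tilde f|\le\frac12$. To identify the lift in case (A), write $F_\tau(y)=f(y)+\chi(y)\xi$. Then $H_\tau(y)=y+\sum_{n\ge0}\lambda^{-n-1}\chi(F_\tau^ny)\xi$, because this map solves the conjugacy equation and is close to the identity.

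**Lemma 5.** Fix distinct $\tau_1,\dots,\tau_q\in[0,\tau_*]$. There are a trigonometric polynomial $\varphi$ and distinct numbers $\beta_1,\dots,\beta_q$, with $|\beta_c|\le\|\varphi\|_\infty$, for which the following holds. Put $\psi_c=\varphi\circ H_{\tau_c}$ and
$$E(\ell,\gamma)=\Big\{u\in\mathbb R:\ \Big|\frac1\ell\sum_{k=0}^{\ell-1}\psi_c(F_{\tau_c}^kp(u))-\beta_c\Big|>\gamma\text{ for some }c\Big\}.$$
For every $\gamma>0$, we have $\operatorname{Leb}(E(\ell,\gamma)\cap I)\to0$ as $\ell\to\infty$, uniformly over unit intervals $I$.

*Proof.* Let $\nu_\tau$ be the SRB measure of $F_\tau$. It is ergodic, and it is the only invariant probability measure that is absolutely continuous along unstable leaves. It is also the equilibrium state of $-\log\|DF_\tau\,\xi\|$, a potential of zero pressure.

Two Hölder potentials with zero pressure and the same equilibrium state are cohomologous, so they agree at fixed points [Bo]. The multiplier of $F_\tau$ at $0$ along $\xi$ is $\tilde f'(0)e^{2\pi\xi_1\tau}$, and $\xi_1\ne0$. Hence the $f$-invariant measures $(H_\tau)_*\nu_\tau$ are pairwise distinct. A real vector space is not a finite union of proper subspaces, so some trigonometric polynomial $\varphi$ makes the numbers $\beta_c=\int\psi_c\,d\nu_{\tau_c}$ distinct.

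Suppose the uniform convergence fails. Then there are $c$, $\delta>0$, a sequence $\ell_n\to\infty$, and sets $A_n\subset[u_n,u_n+1]$ of measure at least $\delta$, on which the average deviates from $\beta_c$ by more than $\gamma$, always with the same sign.

The uniform probability measure on $A_n$ is at most $2e/\delta$ times the measure $\frac12e^{-|u-u_n|}du$. Push both forward by $F_{\tau_c}^kp$, average over $k<\ell_n$, and pass to a subsequence along which both converge. The limits $\nu'$ and $\nu$ are invariant, and $\nu'\le(2e/\delta)\nu$.

By Lemma 3 for one site, $\nu$ is regular. It is thus absolutely continuous along unstable leaves, so $\nu=\nu_{\tau_c}$. Ergodicity gives $\nu'=\nu_{\tau_c}$. This contradicts $|\int\psi_c\,d\nu'-\beta_c|\ge\gamma$. ∎

## 4. Proof of Theorem 1

### Step 1. An eroding rule, and the constants

For a set of sites $\Sigma$, define
$$\operatorname{Maj}\Sigma=\{i:\text{at least two of }i,\ i+e_1,\ i+e_2\text{ lie in }\Sigma\},\qquad R(\Sigma)=\operatorname{Maj}(\Sigma\cup\operatorname{Maj}\Sigma).$$
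In $\mathbb Z^2$, the triangles $\Delta_n=\{i_1\ge0,\ i_2\ge0,\ i_1+i_2\le n\}$ satisfy $\operatorname{Maj}\Delta_n\subset\Delta_{n-1}$. Hence $R(\Delta_n)\subset\Delta_{n-1}$, and Toom's theorem applies to $R$. Let $\varepsilon_0$ be its constant.

Choose the following, in this order.

- Put $\theta=\lambda^{-1/2}$, $D=1+\sup_{\tau\le\tau_*}\|\tilde F_\tau''\|_\infty$ and $a=1+D/(1-\theta)$.
- Take $\Gamma\ge2$ bounding $\|Df\|$ and all $\tilde F_\tau'$, and an integer $K\ge2$ with $\theta^K\Gamma^2<1$.
- Take $\gamma>0$ such that the intervals $J_c=[\beta_c-3\gamma,\beta_c+3\gamma]$ are disjoint, and an integer $P\ge2+2\|\varphi\|_\infty/\gamma$.
- Take a smooth function $S:[-\|\varphi\|_\infty,\|\varphi\|_\infty]^3\to[0,\tau_*]$ that equals $\tau_c$ whenever at least two of its arguments lie in $J_c$. It exists because these $q$ conditions define disjoint compact sets.
- Take $\delta>0$ such that
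$$6KP\,(2e^a\delta)^{1/(6K)}\le\varepsilon_0.\tag{5}$$

Finally, let $\ell$ be a large integer, and put
$$N=P\ell,\qquad m=KN,\qquad E=E(\ell,\gamma).$$
Constants in $O(\cdot)$ below do not depend on $\ell$.

Put $r=\Gamma^{-2\ell}$. Points within distance $r$ stay within distance $\Gamma^{-\ell}$ for $\ell$ iterates of $\tilde F_{\tau_c}$. Since the $\psi_c$ are uniformly continuous, the $r$-neighbourhood of $E$ lies in $E(\ell,\gamma/2)$ for large $\ell$. By Lemma 5 and the choice of $K$, for large $\ell$,
$$\text{Lemma 4 applies to }E,\ \delta,\ r\text{ and }n=K\ell.\tag{6}$$

### Step 2. The coupling

Define
$$B(y)=\frac1N\sum_{j=0}^{N-1}\varphi(f^jy),\qquad h^\flat(y,y',y'')=\kappa_m\big(S(B(y),B(y'),B(y'')),\,y\big),$$
where $y,y',y''$ are the states at $0,e_1,e_2$. We have $\|DB\|=O(\Gamma^N)$ and $\lambda^K>\Gamma$. So (3) gives, for large $\ell$,
$$\|h^\flat\|_{C^1}\le\eta/2+O(\lambda^{-m}\Gamma^N)<\eta.\tag{7}$$

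As motivation only, the self-consistency equation for a frozen field $(s_i)$ is
$$s_i=S\big(\beta(s_i),\beta(s_{i+e_1}),\beta(s_{i+e_2})\big),\qquad\beta(\tau)=\int\varphi\circ H_\tau\,d\nu_\tau .$$
Each constant field $s\equiv\tau_c$ solves it. We now show that each of these solutions gives a phase.

### Step 3. Magnified coordinates

Put $\pi=p\circ\tilde f^{-m}$. For a coupling $h'$, let
$$\tilde T_{h'}(y)_i=\tilde f(y_i)+h'\big((p\tilde f(y_{i+j}))_{j\in\mathcal N}\big),\qquad U_{h'}=\tilde f^m\circ\tilde T_{h'}\circ\tilde f^{-m}.$$
Then $\pi U_{h'}=T_{h'}\pi$. For the coupling $h^\flat$, the relation $\tilde f^m\tilde g_\tau=\tilde G_\tau\tilde f^m$ gives
$$U_{h^\flat}(u)_i=\tilde F_{s_i(u)}(u_i),\qquad s_i(u)=S\big(b(u_i),b(u_{i+e_1}),b(u_{i+e_2})\big),$$
where
$$b(u)=B(f\pi(u))=\frac1N\sum_{j=1}^N\varphi\big(p\tilde f^{\,j-m}(u)\big).$$

The first two derivatives of $\tilde f^{-n}$ are $O(\lambda^{-n})$, by (2) in case (C) and by linearity in case (A). So the first and second derivatives of $b$, and hence of $s_i$, are $O(\lambda^{N-m})=O(\lambda^{-N})$. In these coordinates the field is almost frozen.

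The function $\tilde F_\tau(u)$ has bounded first and second derivatives in $(\tau,u)$, and $\tilde F_\tau'\ge\lambda e^{-2\pi\tau_*}>\theta^{-1}$. For large $\ell$, it follows that $U_{h^\flat}$ is $(\theta,D)$-admissible, with strict inequalities.

For fixed $\ell$, the maps $\tilde f^{\pm m}$ have bounded, uniformly continuous first and second derivatives. So $h^\flat$ has an open neighbourhood $\mathcal U\subset C^2(Y^{\mathcal N})$ such that, for all $h'\in\mathcal U$, the map $U_{h'}$ is $(\theta,D)$-admissible and
$$|U_{h'}(u)_i-\tilde F_{s_i(u)}(u_i)|\le\Gamma^{-\ell}.\tag{8}$$

Fix $h'\in\mathcal U$ and $c\in\{1,\dots,q\}$. Let the $u_i(0)$ be independent with density $\frac12e^{-|u|}$, and define
$$u(t+1)=\begin{cases}\tilde F_{\tau_c}(u(t)),&t<m,\\ U_{h'}(u(t)),&t\ge m.\end{cases}$$
The first $m$ steps only prepare a product initial law at time $m$. Lemma 4 applies to this process.

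Let $Z(t)$ be the set of sites with a wrong reading:
$$Z(t)=\emptyset\quad(t<m),\qquad Z(t)=\{i:b(u_i(t))\notin J_c\}\quad(t\ge m).$$
By (8) and the definition of $S$, for every $t\ge0$,
$$i\notin\operatorname{Maj}Z(t)\quad\Longrightarrow\quad|u_i(t+1)-\tilde F_{\tau_c}(u_i(t))|\le\Gamma^{-\ell}.\tag{9}$$

### Step 4. What is written is later read

For $t\ge m$, let $W_t=\{t-m+1,\dots,t-m+N\}$.

**Lemma 6.** For large $\ell$, the following holds. Suppose that $i\notin\operatorname{Maj}Z(t')$ for all $t'\in W_t$, and that $u_i(t')\notin E$ for all $t'\in W_t\cap\ell\mathbb Z$. Then $i\notin Z(t)$.

*Proof.* Drop the index $i$. At all times $n$ we have $|u(n+1)-\tilde f(u(n))|\le\tau_*+\Gamma^{-\ell}\le1$. Therefore
$$y(n)=\lim_{k\to\infty}\tilde f^{-k}(u(n+k))$$
exists, is an orbit of $\tilde f$, and satisfies $|y(n)-u(n)|\le C_0$. In particular, $|\tilde f^{\,j-m}(u(t))-y(t-m+j)|\le C_0\lambda^{j-m}$. Since $\varphi$ is Lipschitz,
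$$b(u(t))=\frac1N\sum_{n\in W_t}\varphi(p(y(n)))+O(1/N).\tag{10}$$

Consider a block $\{t_0,\dots,t_0+\ell-1\}\subset W_t$ with $t_0\in\ell\mathbb Z$. By (9),
$$|u(t_0+\ell)-\tilde F_{\tau_c}^\ell(u(t_0))|\le\Gamma^{-\ell}(1+\Gamma+\dots+\Gamma^{\ell-1})\le1 .$$
The sequence $z(k)=\tilde H_{\tau_c}\tilde F_{\tau_c}^k(u(t_0))$ is also an orbit of $\tilde f$. By (4), $|z(\ell)-y(t_0+\ell)|\le2C_0+1$. Iterating backwards gives
$$|z(k)-y(t_0+k)|\le(2C_0+1)\lambda^{k-\ell}\qquad(0\le k\le\ell).$$
Hence
$$\sum_{k=0}^{\ell-1}\varphi(p(y(t_0+k)))=\sum_{k=0}^{\ell-1}\psi_c\big(F_{\tau_c}^kp(u(t_0))\big)+O(1).$$
Since $u(t_0)\notin E$, this differs from $\ell\beta_c$ by at most $\ell\gamma+O(1)$.

The window $W_t$ consists of $P-1$ such blocks and $\ell$ further times. So (10) gives
$$|b(u(t))-\beta_c|\le\gamma+\frac{2\|\varphi\|_\infty}P+O(1/\ell)\le3\gamma.\qquad∎$$

Now fix $\ell$ large enough for all the requirements above. None of them depends on $h'$ or $c$.

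### Step 5. Comparison with the eroding rule

Call the time interval $[nm,(n+1)m)$ *epoch $n$*. Let $\Sigma_n$ be the union of the sets $Z(t)$ over epoch $n$, so that $\Sigma_0=\emptyset$.

For $n\ge1$, let $X_n$ be the set of sites $i$ such that $u_i(t)\in E$ for some multiple $t$ of $\ell$ in epoch $n-1$ or $n$. Put
$$X_n^+=\{i:\{i,i+e_1,i+e_2\}\cap X_n\ne\emptyset\}.$$

If $nm\le t<nm+N$, then $W_t$ lies in epoch $n-1$, because $m\ge2N$. For these $t$, Lemma 6 gives
$$Z(t)\subset X_n\cup\operatorname{Maj}\Sigma_{n-1}.$$
For any $t$ in epoch $n$, the window $W_t$ lies in the union of epoch $n-1$ and $[nm,nm+N)$. A second application of Lemma 6 gives
$$\Sigma_n\subset X_n\cup\operatorname{Maj}\big(\Sigma_{n-1}\cup X_n\cup\operatorname{Maj}\Sigma_{n-1}\big)\subset R(\Sigma_{n-1})\cup X_n^+.\tag{11}$$

We next bound the noise $X_n^+$. Let $A$ be a finite set of pairs $(i,n)$. Each event $\{i\in X_n^+\}$ requires one of $6KP$ *witnesses* $(j,t)$ to satisfy $u_j(t)\in E$. A given witness serves at most six pairs $(i,n)$.

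Any choice of one witness for each element of $A$ therefore contains at least $|A|/6$ distinct points. Their times are multiples of $\ell$, so at least $|A|/(6K)$ of the points have times congruent modulo $K\ell$. By (6), a union bound and (5),
$$\mathbb P\big(i\in X_n^+\text{ for all }(i,n)\in A\big)\le(6KP)^{|A|}(2e^a\delta)^{|A|/(6K)}\le\varepsilon_0^{|A|}.$$

Define $\Sigma_0'=\emptyset$ and $\Sigma_n'=R(\Sigma_{n-1}')\cup X_n^+$. By (11) and monotonicity, $\Sigma_n\subset\Sigma_n'$. Toom's theorem applies to $\Sigma_n'$ in each plane parallel to $e_1,e_2$. We conclude that
$$\mathbb P\big(b(u_i(t))\in J_c\big)\ge2/3\qquad\text{for all }i\text{ and all }t\ge m.\tag{12}$$

### Step 6. Conclusion

For $t\ge m$, the sequence $x(t)=\pi(u(t))$ is an orbit of $T_{h'}$, and its laws are translation-invariant. They are regular with a constant independent of $t$: use Lemma 4, then Lemma 3 for the map $\tilde f^{-m}$, then project by $p$. Any limit point $\mu_c$ of their time averages is thus a translation-invariant phase.

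The sets $A_c=\{x:B(f(x_0))\in J_c\}$ are closed and disjoint, and (12) gives $\mu_c(A_c)\ge2/3$. The matrix $(\mu_c(A_{c'}))$ is strictly diagonally dominant, so $\mu_1,\dots,\mu_q$ are linearly independent.

This holds for every $h'\in\mathcal U$. By (7) and $C^2$ approximation, $\mathcal U$ contains a trigonometric polynomial $h(x_0,x_{e_1},x_{e_2})$ with $\|h\|_{C^1}<\eta$. This proves part 3.

For part 1, we have $\|D\Phi_{\varepsilon h}-I\|\le\eta$ in the sup norm on every periodic lattice. For small $\eta$, the expansion or cone conditions of the product map persist with uniform constants. Structural stability along the path $\varepsilon\in[0,1]$ gives the conjugacy. The maps are therefore transitive, and their SRB measures are unique.

For part 2 in case (C), Lemma 3 and time averaging give a phase, and the weak coupling theorem gives uniqueness.

For part 2 in case (A), an $f$-invariant $a$-regular measure is also $a/\lambda$-regular, because $f^{-1}(A+p(z))=f^{-1}A+p(z/\lambda)$. By iteration it is invariant under a dense group of translations. So Haar measure is the only phase at $\varepsilon=0$. ∎

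## 5. Proof of Theorem 2

Here the field is frozen by conditioning on a Markov cell. The constants $\delta$ and $\gamma$ are chosen afresh.

### The coupling

Identify Gács's alphabet with $\{0,\dots,Q-1\}$. Put $I_\alpha=[\alpha/Q,(\alpha+1)/Q)$, and write $[x]=\alpha$ for $x\in I_\alpha$. Let $O_\gamma\subset\mathbb T$ be the open $\gamma$-neighbourhood of the endpoints of these intervals. Choose the following, in this order.

- A number $\delta>0$ with $3\delta^{1/3}+6\delta\le\varepsilon_1$.
- Positive trigonometric polynomials $\rho_\alpha$ of integral one, with $\int_{I_\alpha}\rho_\alpha\ge1-\delta$. Fix $M$ with $M^{-1}\le\rho_\alpha\le M$.
- A number $\gamma>0$ with $12M^2Q\gamma\le\delta$.
- Nonnegative trigonometric polynomials $w_\alpha$ on $\mathbb T^3$ with sum one, such that $w_{\mathrm{Tr}([z])}(z)\ge1-\delta$ whenever no coordinate of $z$ lies in $O_\gamma$. Fejér means of high order of the indicators of $\{z:\mathrm{Tr}([z])=\alpha\}$ have these properties.

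Put
$$\rho(y|z)=\sum_\alpha w_\alpha(z)\rho_\alpha(y),\qquad V(y,z)=\int_0^y\rho(y'|z)\,dy' .$$
Let $G(\cdot,z)$ be the inverse of $V(\cdot,z)$. The function $G$ is real-analytic, $G(\cdot,z)$ fixes the integers, $G(y,z)-y$ is periodic in $y$, and $\partial_yG\ge1/M$.

Let $k>1/\gamma$ be a large multiple of $Q$. Put $f(x)=kx$ and
$$h(z)=k^{-1}\big(G(kz_0,z)-kz_0\big),\qquad z=(z_{-1},z_0,z_1).$$
Constants in $O(\cdot)$ now depend neither on $k$ nor on the volume.

The matrix $D\Phi_{\varepsilon h}$ is tridiagonal. Its diagonal entries are at least $1/M-O(1/k)$, and its other entries are $O(1/k)$. For large $k$, the lift of $\Phi_{\varepsilon h}$ is therefore admissible, and $T_{\varepsilon h}$ expands the $\ell^1$ and $\ell^\infty$ norms by at least $k/M-O(1)>1$. Existence and uniqueness of the phase for small $\varepsilon$ follow as in Step 6.

It is convenient to study $\hat T=f\circ\Phi_h$, which is given by
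$$\hat T(x)_i=G(kx_i,z_i(x)),\qquad z_i(x)=(x_{i-1},x_i,x_{i+1}).$$
Fix $c\in\{0,1\}$. Let the $x_i(1)$ be independent with densities $\rho_{\alpha_i}$, where $\alpha_i=\mathrm{Tr}(\omega^c_{i-1},\omega^c_i,\omega^c_{i+1})$. Put $x(t+1)=\hat T(x(t))$. Define $\sigma(0)=\omega^c$ and $\sigma_i(t)=[x_i(t)]$ for $t\ge1$.

We verify (1). It is clear for $t=0$. For $t\ge1$, it suffices to test it against past events involving finitely many sites. Since the interaction has finite range, we may work on a large periodic lattice $\Lambda$.

### Conditional densities

A *cell* is a set $\prod_{i\in\Lambda}[n_i/k,(n_i+1)/k)$. The cell of $x(t)$ determines $\sigma(t)$.

**Lemma 7.** Let $k$ be large. Given the cells of $x(1),\dots,x(t-1)$, the density of $x(t)$ on $(0,1)^\Lambda$ has the form
$$e^{\Psi(y)}\prod_i\varrho_i(y_i),\qquad|\partial_j\Psi|\le1\text{ for all }j.$$
For $t=1$, $\varrho_i=\rho_{\alpha_i}$. For $t>1$, $\varrho_i=\rho(\cdot\,|z_i(\bar x))$, where $\bar x$ is the centre of the cell of $x(t-1)$.

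*Proof.* The case $t=1$ is immediate. Assume the statement at time $t$, and let $\mathcal L$ be the log-density. Its partial derivatives are $O(1)$. Condition also on the cell of $x(t)$, with indices $n_i$ and centre $\bar x$.

The lift of $\hat T$ is a diffeomorphism of $\mathbb R^\Lambda$, and $G(\cdot,z)$ preserves each interval $[n,n+1)$. So $\hat T$ maps the cell bijectively onto $[0,1)^\Lambda$. The inverse $x(y)$ solves
$$kx_i=n_i+V(y_i,z_i(x)).$$
Differentiating gives
$$(kI-L)\,Dx=\operatorname{diag}\big(\rho(y_i|z_i(x))\big),\qquad L_{ij}=\partial_{x_j}V(y_i,z_i(x)).$$
The matrix $L$ is cyclically tridiagonal, and its entries and their first derivatives are $O(1)$. Thus $\|\partial x/\partial y_j\|_1=O(1/k)$.

Up to a constant, the new function $\Psi$ is
$$\mathcal L(x(y))+\sum_i\log\frac{\rho(y_i|z_i(x(y)))}{\rho(y_i|z_i(\bar x))}-\log\det(I-L/k).$$
Each of the three terms has $y_j$-derivative $O(1/k)$.

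- For the first, use $\|\partial x/\partial y_j\|_1=O(1/k)$.
- For the second, use the same bound together with $\|x-\bar x\|_\infty\le1/k$.
- For the third, use the trace formula. The matrix $(I-L/k)^{-1}$ has bounded entries, and each variable occurs in a bounded number of entries of $L$.

For large $k$ the sum is at most $1$, which closes the induction. ∎

### The error bound

By Lemma 7, $e^\Psi$ varies by a factor less than $3$ when a single coordinate varies.

Let $\mathcal G_t$ be generated by $\sigma(t)$ and the cells at times before $t$. It contains the history $\sigma(0),\dots,\sigma(t)$. Given $\mathcal G_t$ and all other coordinates of $x(t)$, the probability that $x_j(t)\in O_{2\gamma}$ is at most
$$3\cdot\frac{4\gamma M}{(MQ)^{-1}}\le\delta .$$
So, given $\mathcal G_t$, any $n$ specified coordinates all lie in $O_{2\gamma}$ with probability at most $\delta^n$.

Let $\bar x$ be the centre of the cell of $x(t)$. Call $i$ *exposed* if some coordinate of $z_i(\bar x)$ lies in $O_\gamma$. The corresponding coordinate of $x(t)$ then lies in $O_{2\gamma}$. Each coordinate serves at most three sites. Hence, given $\mathcal G_t$, all sites of a set $A'$ are exposed with probability at most $(3\delta^{1/3})^{|A'|}$.

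Now condition also on the cell of $x(t)$. If $i$ is not exposed, then $\rho(\cdot\,|z_i(\bar x))$ gives mass at most $2\delta$ to the letters other than the one prescribed by $\mathrm{Tr}$. By Lemma 7, site $i$ then makes an error with probability at most $6\delta$, even given all other coordinates of $x(t+1)$.

Summing over the exposed subset $A'$ of $A$ gives
$$\mathbb P(\text{all sites of }A\text{ make an error}\mid\mathcal G_t)\le\sum_{A'\subset A}(3\delta^{1/3})^{|A'|}(6\delta)^{|A\setminus A'|}\le\varepsilon_1^{|A|}.$$
This proves (1). By Gács's theorem, on the infinite lattice $\mathbb P(\mathrm{bit}([x_i(t)])=c)\ge2/3$ for all $i$ and all $t\ge1$.

### The two phases

The law of $x(1)$ is the projection of a regular product measure on $\mathbb R^{\mathbb Z}$, namely the one with densities
$$\rho_{\alpha_i}(u)\,\frac{e^{-|u|}}{\sum_{n\in\mathbb Z}e^{-|u+n|}}.$$
By Lemma 3, the laws of $x(t)$ and of $\Phi_h(x(t))$ are regular uniformly in $t$.

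Average the laws of $x(t)$ over time and over lattice translations, and take a limit point $\hat\mu_c$. It is translation-invariant, $\hat T$-invariant and regular. Its one-site marginal is absolutely continuous, so the bound passes to the limit:
$$\hat\mu_c(\mathrm{bit}([x_0])=c)\ge2/3.$$
Thus $\hat\mu_0\ne\hat\mu_1$.

The measures $\mu_c=(\Phi_h)_*\hat\mu_c$ are translation-invariant phases of $T_h$. They are distinct because $f_*\mu_c=\hat\mu_c$. ∎
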